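\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Kor}[Thm]{Corollary}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KM}{\mathbf{K}^{M}}
\newcommand{\KMW}{\mathbf{K}^{MW}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Um}{\mathit{Um}}

\title{Infinitely Many Stably Free Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $n \geq 2$, we construct a polynomial $f$ such that the ring $\CC[x_1,\dots,x_{n+2},1/f]$ has infinitely many pairwise non-isomorphic stably free modules of rank $n$. More generally, a smooth complex variety of dimension $d$ has an affine open subset with infinitely many stably trivial vector bundles of rank $n$ if and only if $2 \leq n \leq d-2$. In particular, the Chern classes of a rank $2$ bundle on a smooth affine fourfold do not determine it up to finitely many possibilities. Using the Vaserstein symbol, we also classify all finitely generated projective modules over $\CC[x_1,\dots,x_4,1/f]$ in terms of $1$-cycles on the hypersurface $f=0$.
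\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we show that a stable isomorphism class of projective modules over a smooth complex affine algebra can contain infinitely many isomorphism classes, and that this happens in the highest rank in which cancellation can fail at all.

Let $R$ be a commutative ring and let $\Um_{n+1}(R)$ be the set of unimodular rows of length $n+1$. The kernel $P(a)$ of such a row $a: R^{n+1} \to R$ is a stably free module of rank $n$. Suppose that $R$ is a smooth affine domain of dimension $d$ over $\CC$. Then stably free modules of rank $n$ are free for $n>d$ by a theorem of Bass \cite{Ba}, for $n=d$ by a theorem of Suslin \cite{Su}, and for $n=d-1$ by a theorem of Fasel, Rao and Swan \cite{FRS}, whose proof rests on the Vaserstein symbol of \cite{SV}. Fasel \cite{F} later proved cancellation for all projective modules of rank $d-1$. On the other hand, Mohan Kumar \cite{MK} constructed a non-free stably free module of rank $p$ in dimension $p+2$ for every prime $p$. Wendt \cite{We} detected these modules in motivic cohomology. Jelonek \cite{J} found non-free stably free modules on a birational model of any variety of dimension at least $7$.

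The first case beyond the cancellation theorems is thus rank $2$ on a fourfold. Syed introduced his generalized Vaserstein symbol \cite{Sy1} largely in order to understand this case. He showed that the oriented stably free modules of rank $2$ are then classified by a Witt group $W_{SL}(R)$ (cf. \cite{Sy2}, \cite{Sy3}). Brazelton, Opie and Syed \cite{BOS} took up the problem of finiteness. A finite cell complex carries only finitely many complex vector bundles with given rank and Chern classes. They prove the same for algebraic bundles of rank $2$ on a smooth affine fourfold $X$, provided that $CH^3(X)/2$ and the motivic cohomology group $H^{5}(X,\ZZ/2(3))$ are finite, and they point out that obstruction theory does not seem to give an unconditional statement.

We prove that there is no such statement, in any rank $n\geq 2$. It suffices to invert one element of a polynomial ring (Theorem \ref{TAffine} in the text):

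\medskip\noindent
\textbf{Theorem 1.} For every $n \geq 2$, there is a non-zero polynomial $f$ such that $\CC[x_1,\dots,x_{n+2},1/f]$ has infinitely many pairwise non-isomorphic stably free modules of rank $n$.
\medskip

By \cite{FRS}, the number of variables is the smallest possible, even for the existence of a single non-free module of rank $n$. The ring in Theorem 1 is factorial, has $K_0=\ZZ$ and has trivial Chow groups in positive codimension, and all the modules in question are holomorphically trivial. We know of no earlier smooth affine variety over an algebraically closed field with infinitely many stably trivial bundles of the same rank.

The same failure occurs in every birational class (Theorem \ref{TBirational} in the text):

\medskip\noindent
\textbf{Theorem 2.} Let $V$ be a smooth complex variety of dimension $d$ and let $n\geq 1$. Some affine open subset of $V$ carries infinitely many pairwise non-isomorphic stably trivial vector bundles of rank $n$ if and only if $2 \leq n \leq d-2$.
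\medskip

In four variables, we can describe all the modules. Let $f\in \CC[x_1,\dots,x_4]$ be non-constant and square-free, let $D\subset \A^4$ be its zero set and let $R=\CC[x_1,\dots,x_4,1/f]$. To $a \in \Um_3(R)$ we attach a class $Z(a) \in CH_1(D)$. If the entries of $a$ are polynomials which cut out a curve, then this curve lies on $D$ and $Z(a)$ is its cycle. We prove (Theorem \ref{TClass} and Corollary \ref{CQuartic} in the text):

\medskip\noindent
\textbf{Theorem 3.} Projective $R$-modules of rank different from $2$ are free. The assignment $P(a) \mapsto Z(a)$ identifies the set of isomorphism classes in rank $2$ with the cokernel of a Bockstein map $CH_2(D)/2 \to CH_1(D)/2$, which is $c \mapsto c^2$ if $D$ is smooth. For very general $f$, there is exactly one class if $\deg f \leq 3$ and there are exactly two if $\deg f=4$.
\medskip

The infinite groups behind Theorems 1 and 2 come from Totaro's theorem \cite{T2}, which builds on work of Schoen \cite{Sch}: the group of $1$-cycles on a very general abelian threefold is infinite modulo every prime $\ell$. Totaro deduced that Witt groups of complex varieties can be infinite. In order to obtain modules of rank $n$, we have to move these cycles to an affine hypersurface $D$ of dimension $n+1$, and we have to show that they survive the indeterminacy of $Z(a)$. For $\ell \mid n$, this indeterminacy lies in the image of a Steenrod operation. We therefore work with a quotient of $CH_1/\ell$ which kills this image and which admits push-forwards along certain affine morphisms. An isogeny argument shows that the quotient is still infinite.

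Two ideas are taken from Mohan Kumar \cite{MK}: the detection of rows by cycles (see also \cite{We}), and the iteration of a binary form of prime degree without zeros over $\CC(t)$. The use of Steenrod operations for stably free modules goes back to Raynaud \cite{Ra}. Since we rely on Totaro's theorem, the polynomials in Theorem 1 are not explicit, and we obtain nothing over $\overline{\mathbb{F}}_p$.

Section \ref{S2} collects the facts on cohomology and Chow groups that we need. In Section \ref{S3}, we define $Z(a)$, bound its indeterminacy and determine its possible values. Section \ref{S4} contains the proofs of the three theorems.

\subsection*{Notation and Conventions}

Schemes are quasi-projective over $\CC$, varieties are integral, and projective modules are finitely generated. Once a prime $\ell$ is fixed, we write $Ch_i(T)=CH_i(T)/\ell$ and $Ch^i(T)=CH^i(T)/\ell$. Sheaf cohomology is taken in the Zariski topology unless stated otherwise.

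\section{Preliminaries on projective modules and cycles}\label{S2}

This section fixes notation and records some consequences of known results.

\subsection{Stably free modules}

For $a,b\in \Um_{n+1}(R)$, the modules $P(a)$ and $P(b)$ are isomorphic if and only if $b=ag$ for some $g \in GL_{n+1}(R)$ (cf. \cite[Section 2.4]{Sy1}). Stably free modules of rank $1$ are free, as one sees by taking determinants. We will also use the following result (cf. \cite{Ba}, \cite{Su} and \cite[Theorem 7.5]{FRS}):

\begin{Thm}\label{TFRS}
Over a smooth affine $\CC$-domain of dimension $d$, every stably free module of rank at least $d-1$ is free.
\end{Thm}

\subsection{Unramified sheaves}

We denote by $\KM_q$, $\KMW_q$ and $\I^q$ the sheaves of Milnor K-theory, of Milnor-Witt K-theory and of powers of the fundamental ideal in the Witt sheaf $\mathbf{W}=\I^0$. We put $\HH^q=\KM_q/2$. By the Milnor conjectures, $\HH^q$ is the sheaf associated to $H^q_{\text{\'et}}(-,\ZZ/2)$, and there are exact sequences
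\[
0 \to \I^{q+1} \to \I^q \to \HH^q \to 0, \qquad 0 \to \I^{q+1} \to \KMW_q \to \KM_q \to 0.
\]
These sheaves are strictly $\A^1$-invariant, and so are higher $\A^1$-homotopy sheaves. Their Zariski and Nisnevich cohomology groups agree and are computed by Gersten complexes (cf. \cite{Mo}, \cite{Ro}). In particular, let $T$ be smooth of pure dimension $d$ and let $B \subset T$ be closed. Then
\[
H^q_B(T,\KM_q)=CH_{d-q}(B), \qquad H^q_B(T,\HH^q)=CH_{d-q}(B)/2,
\]
and $H^p(T,\HH^q)=0$ for $p>q$. Under these identifications, pull-back along a morphism of smooth schemes is the refined pull-back of cycles.

\begin{Lem}\label{LVan}
Let $X$ be a smooth affine variety of dimension $d \geq 3$. Then $H^p(X,\I^d)=0$ for $p \geq d-2$.
\end{Lem}

\begin{proof}
The field $\CC(X)$ has cohomological dimension $d$, so $\I^d=\HH^d$ on $X$. The Bloch-Ogus spectral sequence \cite{BO}
\[
E_2^{p,q}=H^p(X,\HH^q)\Rightarrow H^{p+q}_{\text{\'et}}(X,\ZZ/2)
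\]
is concentrated in the range $p \leq q \leq d$. For $p\geq d-2$, no non-zero differential enters or leaves $E_2^{p,d}$. This group is therefore a subquotient of $H^{p+d}_{\text{\'et}}(X,\ZZ/2)$, which vanishes because $X$ is affine and $p>0$.
\end{proof}

\subsection{Chow groups modulo a prime}

Let $\ell$ be a prime.

\begin{Lem}\label{LFin}
\begin{itemize}
\item[a)] If $\dim T \leq m$, then $Ch_i(T)$ is finite for $i \geq m-1$.
\item[b)] If $T$ is smooth and projective, then the torsion subgroup of $CH^2(T)$ has finite image in $Ch^2(T)$.
\end{itemize}
\end{Lem}

\begin{proof}
In a), only $i=m-1$ needs an argument. Removing a closed subset of dimension less than $m$ changes $CH_{m-1}$ by a finitely generated group. By resolution of singularities, we may thus assume that $T$ is a smooth projective variety of dimension $m$. Then $CH_{m-1}(T)=Pic(T)$ is an extension of a finitely generated group by a divisible group.

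For b), the subgroup of $CH^2(T)$ killed by $\ell$ is finite by a theorem of Merkurjev and Suslin \cite[\S 18]{MS}. Hence the $\ell$-primary torsion subgroup is the sum of a finite group and a divisible group. Torsion of order prime to $\ell$ maps to zero.
\end{proof}

The next result is due to Totaro (cf. \cite[Theorem 3.1]{T2}):

\begin{Thm}\label{TTot}
If $A$ is a very general principally polarized complex abelian threefold, then $Ch_1(A)$ is infinite for every prime $\ell$.
\end{Thm}

We use Brosnan's Steenrod operations \cite{Br}. For smooth $T$, there is an operation $P^1: Ch^j(T) \to Ch^{j+\ell-1}(T)$. It is a derivation, commutes with pull-backs and satisfies $P^1(x)=x^\ell$ for $x\in Ch^1(T)$. For arbitrary $T$, there is a homological operation
\[
\Phi: Ch_{\ell}(T) \to Ch_1(T),
\]
which is additive and commutes with proper push-forward and with restriction to open subschemes. If $T$ is smooth, then $\Phi-P^1$ is multiplication by a characteristic class of degree $\ell-1$ of the tangent bundle. So $\Phi=P^1$ if the tangent bundle is stably trivial.

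For smooth $T$, let $s_j:K_0(T) \to CH^j(T)$ be the additive map which sends a vector bundle with Chern roots $x_i$ to $\sum_i x_i^j$.

\begin{Lem}\label{LSt}
Let $n\geq 2$ be divisible by $\ell$, and let $T$ be smooth of pure dimension $n+1$ with stably trivial tangent bundle. Then the image of $s_n(K_0(T))$ in $Ch_1(T)$ is contained in $\Phi(Ch_\ell(T))$.
\end{Lem}

\begin{proof}
The splitting principle gives $P^1(s_j(y))=j\, s_{j+\ell-1}(y)$. Take $j=n-\ell+1$. This number is positive and congruent to $1$ modulo $\ell$, and $s_j(y)$ has dimension $\ell$. Hence $s_n(y)=\Phi(s_j(y))$ in $Ch_1(T)$.
\end{proof}

\section{The cycle of a unimodular row}\label{S3}

Throughout this section, $n \geq 2$ and $W$ is a smooth affine scheme of pure dimension $n+2$. We fix a non-zero-divisor $h\in \mathcal{O}(W)$ with zero scheme $D$, and we put $X=W\setminus D$ and $R=\mathcal{O}(X)$.

\subsection{Definition and basic properties}

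The boundary map
\[
H^n(\A^{n+1}\setminus 0,\KM_{n+1}) \to H^{n+1}_{0}(\A^{n+1},\KM_{n+1})=\ZZ
\]
is an isomorphism. Let $\xi$ be the preimage of the class of the origin.

\begin{Def}
For a row $a\in\Um_{n+1}(R)$, viewed as a morphism $X \to \A^{n+1}\setminus 0$, we let $Z(a)$ be the image of $a^*\xi$ under the boundary map
\[
\partial: H^n(X,\KM_{n+1}) \to H^{n+1}_D(W,\KM_{n+1})=CH_1(D).
\]
\end{Def}

This construction commutes with flat pull-back.

\begin{Lem}\label{LBasic}
\begin{itemize}
\item[a)] The class $Z(a)$ does not change when the entries of $a$ are multiplied by units of $R$.
\item[b)] If the entries of $a$ lie in $\mathcal{O}(W)$, then $Z(a)$ is the image in $CH_1(D)$ of the localized top Chern class of the section $a$ of $\mathcal{O}_W^{n+1}$. If the zero scheme of $a$ is a curve, then $Z(a)$ is its fundamental cycle.
\end{itemize}
\end{Lem}

\begin{proof}
Let $G=\mathbb{G}_m^{n+1}$. As $H^n(G\times \A^{n+1},\KM_{n+1})=0$, the boundary map
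\[
H^n(G\times(\A^{n+1}\setminus 0),\KM_{n+1})\to CH^0(G\times 0)
\]
is injective. The pull-backs of $\xi$ along the projection and along the coordinatewise action both have boundary $[G\times 0]$. Hence they agree, which proves a).

In b), the row extends to a morphism $W \to \A^{n+1}$. By naturality of the boundary map, $Z(a)$ is the refined pull-back of the origin. This is the localized top Chern class, and the last claim follows from \cite[Proposition 14.1]{Fu}.
\end{proof}

\subsection{Rows with isomorphic kernels}

In order to compare two rows, we double the divisor $D$ and use an invertible matrix as a clutching function. The smooth affine model for this doubling is a pull-back of the quadric $Q_2$ of \cite{ADF}.

\begin{Prop}\label{PInd}
Assume that $D$ is smooth, and let $a,b\in \Um_{n+1}(R)$. If $P(a)\cong P(b)$, then $Z(b)-Z(a)\in s_n(K_0(D))$.
\end{Prop}

\begin{proof}
By Lemma \ref{LBasic}, we may multiply $a$ and $b$ by a power of $h$ and assume that their entries are regular on $W$. Write $b=ag$ with $g \in GL_{n+1}(R)$. We consider
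\[
\widetilde W=\{u(1-u)=hv\}\subset W\times \A^2
\]
with its projection $p$ to $W$. Put $D_0=\{h=0,\,u=0\}$ and $D_1=\{h=0,\,u=1\}$. Let $i_0,i_1$ be their inclusions into $\widetilde W$, and let $U_0,U_1$ be their open complements. Then $U_0\cup U_1=\widetilde W$ and $U_0\cap U_1=p^{-1}(X)$.

The function $w=(1-u)/h=v/u$ is regular on $U_0$. It gives an isomorphism $U_0\cong W\times\A^1$ over $W$, with inverse given by $u=1-hw$ and $v=uw$. By symmetry, $U_1\cong W\times \A^1$ as well. Thus $\widetilde W$ is smooth, and $D_0$ and $D_1$ are copies of $D\times \A^1$ with trivial normal bundles. We also write $p$ for their projections to $D$.

In the exact sequence
\[
H^n(\widetilde W,\KM_{n+1})\to H^n(U_0,\KM_{n+1})\to CH^n(D_0)\xrightarrow{i_{0*}} CH^{n+1}(\widetilde W),
\]
the first map is surjective, since every class on $U_0$ is pulled back from $W$. Therefore $i_{0*}p^*: CH^n(D)\to CH^{n+1}(\widetilde W)$ is injective.

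Glue the trivial bundles of rank $n+1$ on $U_0$ and $U_1$ by means of $g$. We obtain a vector bundle $E$ on $\widetilde W$ with a section which equals $a$ on $U_0$ and $b$ on $U_1$. This section vanishes only along $D_1\subset U_0$ and $D_0\subset U_1$, so
\[
c_{n+1}(E)=i_{1*}p^*Z(a)+i_{0*}p^*Z(b).
\]
The same formula for $b=a$ and $g=1$ reads $0=i_{1*}p^*Z(a)+i_{0*}p^*Z(a)$. By subtraction,
\begin{equation}\label{E1}
c_{n+1}(E)=i_{0*}p^*(Z(b)-Z(a)).
\end{equation}

Since $E$ is trivial on $U_0$, we have $[E]-(n+1)=i_{0*}p^*y$ for some $y\in K_0(D)$. We apply Riemann-Roch without denominators \cite[Theorem 15.3]{Fu} to the divisor $D_0$. Its normal bundle is trivial, and
\[
\prod_i \frac{1+x_i}{1+x_i-\nu}\equiv 1+\nu\sum_i \frac{1}{1+x_i} \pmod{\nu^2}.
\]
Hence the total Chern class satisfies
\[
c(i_{0*}F)=1+i_{0*}\sum_{j\geq 0}(-1)^j s_j(F)
\]
for every vector bundle $F$ on $D_0$. Any product of two classes in the image of $i_{0*}$ vanishes by the self-intersection formula, so this identity extends to $K_0(D_0)$. We conclude that $c_{n+1}(E)=(-1)^n i_{0*}p^*s_n(y)$. Comparing with (\ref{E1}) and using the injectivity of $i_{0*}p^*$, we get $Z(b)-Z(a)=(-1)^ns_n(y)$.
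\end{proof}

\subsection{Realization of cycles}

\begin{Prop}\label{PReal}
If $W$ is an open subscheme of $\A^{n+2}$, then $Z:\Um_{n+1}(R)\to CH_1(D)$ is surjective.
\end{Prop}

\begin{proof}
The map $\partial$ is surjective because $CH_1(W)=0$. The map
\[
H^n(X,\KMW_{n+1})\to H^n(X,\KM_{n+1})
\]
is surjective because $H^{n+1}(X,\I^{n+2})=0$ by Lemma \ref{LVan}.

By Morel's theorem \cite{Mo}, the space $\A^{n+1}\setminus 0$ is $\A^1$-$(n-1)$-connected, and its $n$-th homotopy sheaf is $\KMW_{n+1}$. Its first Postnikov section is a map to $K(\KMW_{n+1},n)$, and the corresponding cohomology class reduces to $\pm\xi$. The obstructions to lifting a class in $H^n(X,\KMW_{n+1})$ to $[X,\A^{n+1}\setminus 0]_{\A^1}$ lie in the groups
\[
H^{i+1}(X,\pi_i^{\A^1}(\A^{n+1}\setminus 0)), \qquad i\geq n+1.
\]
For $i>n+1$, they vanish because $\dim X=n+2$. For $i=n+1$, note that the restriction $H^{n+2}(\A^{n+2},M)\to H^{n+2}(X,M)$ is surjective for every strictly $\A^1$-invariant sheaf $M$, since cohomology with supports vanishes in degree $n+3$. Its source is zero, so this obstruction vanishes too.

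Finally, $X$ is smooth and affine. Hence every element of $[X,\A^{n+1}\setminus 0]_{\A^1}$ is represented by a morphism of schemes, i.e. by a unimodular row (cf. \cite[Remark 8.10]{Mo}, \cite[\S 4.2]{AHW}).
\end{proof}

\section{Main results}\label{S4}

We first introduce the quotient of $Ch_1$ mentioned in the introduction and construct hypersurfaces on which it is infinite. This gives Theorems 1 and 2. In the last subsection, we compute the Vaserstein symbol of an open subset of $\A^4$ and prove Theorem 3.

\subsection{Cycles modulo norms and Steenrod operations}

Fix a prime $\ell$. We consider schemes $T$ equipped with a unit $t\in\mathcal{O}(T)^\times$, and morphisms which respect these units. Let $\kappa:T'\to T$ be the finite \'etale cover obtained by adjoining an $\ell$-th root of $t$.

\begin{Def}
We set $\Omega(T)=Ch_1(T)/\bigl(\kappa_*Ch_1(T')+\Phi(Ch_\ell(T))\bigr)$.
\end{Def}

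\begin{Lem}\label{LOmega}
\begin{itemize}
\item[a)] Push-forward of cycles makes $\Omega$ covariant for proper morphisms.
\item[b)] Let $B\subset T$ be a closed subscheme on which $t$ has an $\ell$-th root. Then restriction is an isomorphism $\Omega(T)\to\Omega(T\setminus B)$.
\end{itemize}
\end{Lem}

\begin{proof}
Both $\kappa_*$ and $\Phi$ commute with proper push-forward, which proves a). They also commute with restriction to open subschemes, and restriction is surjective on Chow groups. Hence the localization sequence induces an exact sequence
\[
\Omega(B)\to\Omega(T)\to\Omega(T\setminus B)\to 0.
\]
In the situation of b), the cover $B'\to B$ has a section, so $\Omega(B)=0$.
\end{proof}

\begin{Prop}\label{PThree}
There exist a smooth projective threefold $\overline Y$ and a non-constant function $t\in\CC(\overline Y)$ such that $\Omega(Y)$ is infinite for every non-empty open subset $Y\subset\overline Y$ on which $t$ is a unit.
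\end{Prop}

\begin{proof}
Let $A$ be an abelian threefold as in Theorem \ref{TTot}, and let $[\ell]$ denote multiplication by $\ell$ on $A$. By Beauville's decomposition \cite{Be}, the space $CH_1(A)\otimes\mathbb{Q}$ is a direct sum of subspaces on which $[\ell]_*$ acts by $\ell^{2+s}$, where $-1\leq s\leq 2$. So for each $z\in CH_1(A)$, the class
\[
([\ell]_*-\ell)([\ell]_*-\ell^2)([\ell]_*-\ell^3)([\ell]_*-\ell^4)\,z
\]
is torsion. It is congruent to $[\ell^4]_*z$ modulo $\ell$. By Lemma \ref{LFin}b), the endomorphism $[\ell^4]_*$ of $Ch_1(A)$ has finite image. Its cokernel is therefore infinite.

Write $[\ell^4]$ as a composite of isogenies of degree $\ell$. A composite of homomorphisms with finite cokernels has finite cokernel. Hence there is an isogeny $\varphi:A_1\to A_2$ of degree $\ell$ for which $Ch_1(A_2)/\varphi_*Ch_1(A_1)$ is infinite. We put $\overline Y=A_2$. By Kummer theory, $\CC(A_1)=\CC(A_2)(t^{1/\ell})$ for some non-constant $t$.

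Let $Y\subset A_2$ be a non-empty open subset on which $t$ is a unit. Then $Y'\cong\varphi^{-1}(Y)$, as both are the normalization of $Y$ in $\CC(A_1)$. The kernel of the surjection
\[
Ch_1(A_2)/\varphi_*Ch_1(A_1)\to Ch_1(Y)/\kappa_*Ch_1(Y')
\]
is a quotient of $Ch_1(A_2\setminus Y)$, which is finite by Lemma \ref{LFin}a). The group $Ch_\ell(Y)$ is finite by the same lemma, because $\ell\geq 2$. Thus $\Omega(Y)$ is infinite.
\end{proof}

\subsection{A tower of hypersurfaces}

We now pass from threefolds to affine hypersurfaces of any dimension. The product with an affine line would not do, since $Ch_1(Y\times\A^1)=Ch_0(Y)=0$ for affine $Y$. Instead, we use fibrations by curves whose points at infinity lie over the cover $\kappa$.

\begin{Prop}\label{PTower}
Let $n\geq 2$. There exist non-zero polynomials $g,h$ on $\A^{n+2}$ such that the subscheme $D=\{h=0,\,g\neq0\}$ is smooth and carries a unit $t$ for which $\Omega(D)$ is infinite.
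\end{Prop}

\begin{proof}
Put $r=n-2$, and let $\overline Y$ and $t$ be as in Proposition \ref{PThree}. Complete $t$ to a transcendence basis $t,\alpha,y$ of $\CC(\overline Y)$ and set $u_0=\alpha^{\ell^r}$. Let $z$ be a primitive element of $\CC(\overline Y)$ over $\CC(t,u_0,y)$. Then $(t,y,z,u_0)$ maps $\overline Y$ birationally onto an integral hypersurface $\{h_0=0\}\subset\A^4$. We choose a polynomial $g_0$ such that
\[
Y=\{h_0=0,\ g_0\neq 0\}
\]
is identified with a non-empty open subset of $\overline Y$ on which $t$ and $\alpha$ are units.

Let $t,y,z,u_r,v_1,\dots,v_r$ be coordinates on $\A^{n+2}$. Define polynomials $u_{r-1},\dots,u_0$ by
\[
u_{j-1}=u_j^\ell-t\,v_j^\ell \qquad (1\leq j\leq r),
\]
and let $g$ and $h$ be the pull-backs of $g_0$ and $h_0$ along $(t,y,z,u_0):\A^{n+2}\to\A^4$. Then $D$ is the top $T_r$ of the tower
\[
T_0=Y, \qquad T_j=\{u_j^\ell-t\,v_j^\ell=u_{j-1}\}\subset T_{j-1}\times\A^2.
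\]

We show by induction that $T_j$ is smooth of pure dimension $3+j$, and that $du_j\neq0$ at all points of $T_j$ where $u_j=0$. For $j=0$, this holds because $u_0$ is a unit on $Y$. Let $j\geq 1$. At a point with $u_j\neq 0$, the equation of $T_j$ has non-zero derivative with respect to $u_j$. At a point with $u_j=0$, both claims follow if the function $t\,v_j^\ell+u_{j-1}$ on $T_{j-1}\times\A^1$ has non-zero differential. This is clear if $v_j\neq0$. If $v_j=0$, then $u_{j-1}=0$ and the differential is $du_{j-1}\neq 0$. In particular, $D$ is smooth.

Next, consider the scheme
\[
\overline T_j=\{u_j^\ell-t\,v_j^\ell=u_{j-1}w^\ell\}\subset T_{j-1}\times\PP^2,
\]
which is proper over $T_{j-1}$ and contains $T_j$ as the open subscheme $w\neq 0$. On the closed subscheme $w=0$, we have $v_j\neq0$ and $t=(u_j/v_j)^\ell$. Lemma \ref{LOmega} therefore gives a homomorphism
\[
\pi_j:\Omega(T_j)\cong\Omega(\overline T_j)\to\Omega(T_{j-1}).
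\]
The formulas $u_i=\alpha^{\ell^{r-i}}$ and $v_i=0$ for $1\leq i\leq j$ define a section $\sigma_j:Y\to T_j$. It is a closed immersion into both $T_j$ and $\overline T_j$, as these schemes are separated over $Y$. Hence $\pi_j\sigma_{j*}=\sigma_{j-1*}$, where $\sigma_0=id_Y$. It follows that $\sigma_{r*}:\Omega(Y)\to\Omega(D)$ is split injective. So $\Omega(D)$ is infinite.
\end{proof}

\subsection{Infinitely many stably free modules}

\begin{Thm}\label{TAffine}
For every $n\geq2$, there is a non-zero polynomial $f$ in $n+2$ variables such that $R=\CC[x_1,\dots,x_{n+2},1/f]$ has infinitely many pairwise non-isomorphic modules $P$ with $P\oplus R\cong R^{n+1}$.
\end{Thm}

\begin{proof}
Let $\ell$ be a prime factor of $n$, and let $g,h,D$ be as in Proposition \ref{PTower}. We apply Section \ref{S3} to $W=\{g\neq0\}$ and put $f=gh$. The tangent bundle of $D$ is stably trivial, since $D$ is a smooth hypersurface in $W$. By Proposition \ref{PInd} and Lemma \ref{LSt}, the class of $Z(a)$ in $\Omega(D)$ depends only on the isomorphism class of $P(a)$. By Proposition \ref{PReal}, the resulting map
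\[
\Um_{n+1}(R)/GL_{n+1}(R)\to\Omega(D)
\]
is surjective. Its target is infinite.
\end{proof}

The complex manifold $\{f\neq 0\}$ is Stein and has the homotopy type of a cell complex of dimension at most $n+2\leq 2n$. Stably trivial bundles of rank $n$ on it are thus topologically trivial, and hence holomorphically trivial by the Oka-Grauert principle.

\begin{Thm}\label{TBirational}
Let $V$ be a smooth variety of dimension $d$ and let $n\geq1$. The following statements are equivalent:
\begin{itemize}
\item[a)] $2\leq n\leq d-2$;
\item[b)] some affine open subset of $V$ carries a non-trivial stably trivial vector bundle of rank $n$;
\item[c)] some affine open subset of $V$ carries infinitely many pairwise non-isomorphic stably trivial vector bundles of rank $n$.
\end{itemize}
\end{Thm}

\begin{proof}
Clearly c) implies b), and b) implies a) by Theorem \ref{TFRS}. Assume a), and let $\ell$, $W$, $D$ and $X=W\setminus D$ be as in the previous proof.

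We first construct an open subset $V_1\subset V$ with trivial tangent bundle and a finite flat morphism $\rho:V_1\to\A^d$ of degree $\delta$ prime to $\ell$. Let $\overline V$ be the blow-up of a point on a smooth projective model of $V$. The exceptional divisor $E$ satisfies $E^d=\pm1$. Choose an effective divisor $B$ on $\overline V$ whose complement is isomorphic to an open subset of $V$ and has trivial tangent bundle. Let $L$ be an ample divisor. For large $m$, the divisor $H=\ell mL+E$ is very ample, and $\mathcal{O}(H)$ has a non-zero section $e_0$ which vanishes on $B$. For general sections $e_1,\dots,e_d$, the map $(e_0:\dots:e_d)$ is a finite morphism $\overline V\to\PP^d$ of degree $\delta=H^d\equiv\pm1$ modulo $\ell$. It is flat because both varieties are smooth. We take $V_1=\{e_0\neq0\}$.

Write $\A^d=\A^{n+2}\times\A^{d-n-2}$. By Kleiman's transversality theorem, we may compose $\rho$ with a general translation and assume that
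\[
W^{\rho}=\rho^{-1}(W\times0) \quad\text{and}\quad D^{\rho}=\rho^{-1}(D\times0)
\]
are smooth. The scheme $D^{\rho}$ has trivial normal bundle in $V_1$, so its tangent bundle is stably trivial.

Now let $U=\rho^{-1}(X\times\A^{d-n-2})$, an affine open subset of $V$ which maps to $X$. Let $a$ and $b$ be unimodular rows of length $n+1$ on $X$, and suppose that $P(a)$ and $P(b)$ become isomorphic on $U$. Then they become isomorphic on the closed subscheme $W^{\rho}\setminus D^{\rho}$ of $U$. By Proposition \ref{PInd} and Lemma \ref{LSt}, the class $\rho^*(Z(b)-Z(a))$ vanishes in $\Omega(D^{\rho})$. Pushing forward, we get $\delta\,(Z(b)-Z(a))=0$ in $\Omega(D)$. Since $\delta$ is prime to $\ell$, the classes of $Z(a)$ and $Z(b)$ in $\Omega(D)$ agree. These classes take infinitely many values, which proves c).
\end{proof}

\subsection{The Vaserstein symbol of an open subset of affine $4$-space}

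From now on, $\ell=2$. Let $f\in\CC[x_1,\dots,x_4]$ be non-constant and square-free. We apply Section \ref{S3} with $n=2$, $W=\A^4$ and $h=f$. So $D=\{f=0\}$ and $R=\mathcal{O}(X)=\CC[x_1,\dots,x_4,1/f]$. Since $K_0(R)=\ZZ$, all projective $R$-modules are stably free.

The group $W_{SL}(R)$ consists of the alternating matrices of Pfaffian $1$, up to adding standard hyperbolic planes and up to congruence by matrices of determinant $1$. We use the following theorem of Syed (cf. \cite[Theorem 3.9]{Sy3}; see also \cite[Theorem 4.13]{BOS}):

\begin{Thm}\label{TSyed}
If $S$ is a smooth affine $\CC$-domain of dimension $4$, then the Vaserstein symbol induces a bijection $\Um_3(S)/SL_3(S)\to W_{SL}(S)$.
\end{Thm}

The extension $0\to\HH^3\to\I^2/\I^4\to\HH^2\to0$ defines a Bockstein map
\[
\beta:Ch_2(D)=H^2_D(\A^4,\HH^2)\to H^3_D(\A^4,\HH^3)=Ch_1(D).
\]
Suppose that $D$ is smooth. Then $f$ trivializes its normal bundle, and the Gersten complexes with supports in $D$ are shifts of the Gersten complexes of $D$. Thus $\beta$ is the Bockstein map $Ch^1(D)\to Ch^2(D)$ of the extension $\I/\I^3$ on $D$. By \cite[Theorem 1.1]{T1}, it is the Steenrod operation $c\mapsto c^2$.

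\begin{Prop}\label{PWitt}
There is an isomorphism $W_{SL}(R)\cong \mathrm{coker}(\beta)$ which sends the Vaserstein symbol of $a\in\Um_3(R)$ to the class of $Z(a)$.
\end{Prop}

\begin{proof}
Let $W^2(X)$ be the Witt group of symplectic bundles on $X$. The natural map $W_{SL}(R)\to W^2(X)$ is an isomorphism. Indeed, a symplectic module becomes free after adding hyperbolic planes, and rescaling one basis vector makes its Pfaffian equal to $1$. This gives surjectivity. For injectivity, note that every hyperbolic module is stably a sum of standard planes, and that an isometry between matrices of Pfaffian $1$ has determinant $1$.

Under this isomorphism, the Vaserstein symbol of $a$ is the class of $(P(a),\chi_a)$, where $\chi_a$ is the alternating form given by the trivialization of $\det P(a)$ (cf. \cite[Section 4.1]{Sy1}). Signs play no role, as $-1$ is a square.

For smooth varieties $T$ of dimension at most $4$, the Gersten-Witt spectral sequence gives an isomorphism $W^2(T)\cong H^2(T,\mathbf{W})$ (cf. \cite{BW}). It is the edge map of the descent spectral sequence, and hence is natural in $T$ (cf. \cite{H}).

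The Chow groups of $X$ vanish in positive codimension. So $H^p(X,\HH^q)=0$ whenever $p\geq q$ and $p>0$. It follows that $H^2(X,\I^2)\cong H^2(X,\I)\cong H^2(X,\mathbf{W})$, and that the sequence
\[
H^1(X,\HH^2)\to H^2(X,\I^3)\to H^2(X,\mathbf{W})\to0
\]
is exact. By Lemma \ref{LVan}, the map $H^2(X,\I^3)\to H^2(X,\HH^3)$ is an isomorphism. Since $H^p(\A^4,\HH^q)=0$ for $p>0$, the boundary maps
\[
H^1(X,\HH^2)\to Ch_2(D), \qquad H^2(X,\HH^3)\to Ch_1(D)
\]
are isomorphisms as well. They commute with the Bockstein maps. Altogether, $W_{SL}(R)\cong H^2(X,\mathbf{W})\cong\mathrm{coker}(\beta)$.

It remains to identify the symbol. For $Q=\A^3\setminus0$, the boundary map at the origin identifies the three groups in
\[
H^2(Q,\mathbf{W})\leftarrow H^2(Q,\I^3)\rightarrow H^2(Q,\HH^3)
\]
with $\ZZ/2$, and both arrows are isomorphisms. Let $\eta$ be the generator of the middle group. It maps to the reduction of $\xi$ on the right, so the image of $a^*\eta$ in $\mathrm{coker}(\beta)$ is the class of $Z(a)$.

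The symplectic module $(P(a),\chi_a)$ is pulled back from a universal symplectic bundle on $Q$. The class of this bundle in $H^2(Q,\mathbf{W})$ is either the image of $\eta$ or zero. In the first case, the claim follows by naturality. In the second case, all Vaserstein symbols would vanish, so $W_{SL}(R)=0$ by Theorem \ref{TSyed}, and the claim would hold trivially.
\end{proof}

\begin{Thm}\label{TClass}
Every projective $R$-module of rank different from $2$ is free. Every projective $R$-module of rank $2$ is isomorphic to some $P(a)$, and $P(a)\mapsto Z(a)$ is a bijection from the set of isomorphism classes of such modules onto $\mathrm{coker}(\beta)$. If $D$ is smooth, this group is
\[
CH^2(D)/\langle\, 2z,\ c^2 \mid z\in CH^2(D),\ c\in Pic(D)\,\rangle.
\]
\end{Thm}

\begin{proof}
The first claim follows from Theorem \ref{TFRS}. In particular, $P\oplus R\cong R^3$ if $P$ has rank $2$. By Theorem \ref{TSyed} and Proposition \ref{PWitt}, the map $Z$ induces a bijection $\Um_3(R)/SL_3(R)\to\mathrm{coker}(\beta)$. By Lemma \ref{LBasic}a), it is also invariant under diagonal matrices. Hence the orbits of $SL_3(R)$ and $GL_3(R)$ coincide. The last claim follows from the description of $\beta$ above.
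\end{proof}

Finiteness therefore depends only on the birational types of the components of $D$:

\begin{Kor}\label{CFinite}
The following statements are equivalent:
\begin{itemize}
\item[a)] there are infinitely many isomorphism classes of projective $R$-modules of rank $2$;
\item[b)] the group $W_{SL}(R)$ is infinite;
\item[c)] some irreducible component of $D$ is birational to a smooth projective threefold $Y$ for which $CH_1(Y)/2$ is infinite.
\end{itemize}
\end{Kor}

\begin{proof}
By Lemma \ref{LFin}a), the group $Ch_2(D)$ is finite. So a) and b) are both equivalent to the infinitude of $Ch_1(D)$. By the same lemma, removing a closed subset of dimension at most $2$ changes $Ch_1$ only by a finite group. This gives the equivalence with c).
\end{proof}

In low degrees, we can count the modules:

\begin{Kor}\label{CQuartic}
Assume that $\deg f\leq4$, and that the closure $Y\subset\PP^4$ of $D$ and its hyperplane section at infinity $S$ are smooth.
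\begin{itemize}
\item[a)] If $S$ contains a curve of odd degree, then all projective $R$-modules are free. This is always the case if $\deg f\leq3$.
\item[b)] Otherwise, there is exactly one non-free projective $R$-module up to isomorphism. This is the case for very general $f$ of degree $4$. If coordinates are chosen so that $D$ contains the line $x_1=x_2=x_3=0$, then this module is $P(x_1,x_2,x_3)$.
\end{itemize}
\end{Kor}

\begin{proof}
By the Lefschetz theorems, $Pic(D)=0$ and the degree identifies $H_2(Y,\ZZ)$ with $\ZZ$. The Fano threefold $Y$ is rationally connected. Hence homological and algebraic equivalence agree for $1$-cycles on $Y$ (cf. \cite[Theorem 1]{BS}). Algebraically trivial cycles form a divisible group, and $Y$ contains a line. So the degree gives an isomorphism $Ch_1(Y)\cong\ZZ/2$.

It follows that $\mathrm{coker}(\beta)=Ch_1(D)$ is the quotient of $\ZZ/2$ by the degrees of the curves on $S$. A smooth surface of degree at most $3$ in $\PP^3$ contains a line. On a very general quartic surface, all curves have degree divisible by $4$, by the Noether-Lefschetz theorem. In case b), a line on $Y$ is not contained in $S$, and its affine part generates $Ch_1(D)=\ZZ/2$. We conclude by Theorem \ref{TClass} and Lemma \ref{LBasic}b).
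\end{proof}

\end{document}
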